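\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ker}{\operatorname{Ker}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Higher finiteness properties of Torelli groups and of their algebraic fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
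\keywords{Torelli group, Johnson filtration, property $FP_n$, algebraic fibering, Novikov homology, bounded generation}

\begin{abstract}
We give a criterion for the kernel of an epimorphism onto a Chevalley group over $\Z$ to be of type $FP_n$. We deduce that the Torelli group of a surface of genus $g\geq 3$ is of type $FP_{g-2}$. We also show that its algebraic fibers, the Johnson kernel, and all terms of the Johnson filtration and of the lower central series are of type $FP_{g-3}$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KV} Kochloukova and Vidussi, building on work of Friedl and Vidussi \cite{FV}, found normal subgroups with higher finiteness properties in an extension $1\to K\to G\to\Gamma\to 1$. Their method has three steps. First $\Gamma$ is replaced by a free group, so that $G$ becomes an amalgam $\Pi$ of mapping tori $K\rtimes\langle s\rangle$. Next $\Sigma$-theory is applied to one stable letter $s$ at a time. Finally one descends from $\Pi$ to $G$, using finiteness in one degree less. The subgroups obtained are \emph{algebraic fibers}, that is, kernels of epimorphisms $G\to\Z$, and $\Gamma$ must have infinite abelianization. In this paper we study the subgroup $K$ itself, also through mapping tori, for arithmetic groups $\Gamma$ with no characters at all. We settle the question of whether, for each $n$, the Torelli groups of large genus are of type $FP_n$.

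Here a group $G$ has \emph{type $FP_n$} when $\Z$ admits a free resolution over $\Z G$ whose terms of degree at most $n$ have finite rank. A \emph{character} is a non-zero homomorphism $\chi\colon G\to\R$. Its \emph{Novikov ring} $\widehat{\Z G}_\chi$ consists of the formal integral combinations of elements of $G$ that have only finitely many terms below any given value of $\chi$.

Given an extension as above and $\gamma\in\Gamma$ of infinite order, let $\Pi_\gamma\cong K\rtimes\Z$ be the preimage of $\langle\gamma\rangle$ in $G$, and let $\chi_\gamma\colon\Pi_\gamma\to\langle\gamma\rangle\cong\Z$ be the projection. We say that $\gamma$ satisfies condition $(N_n)$ if
\[
H_i\bigl(\Pi_\gamma;(\widehat{\Z\Pi_\gamma})_{\chi}\bigr)=0\qquad\text{for } i\leq n \text{ and } \chi=\pm\chi_\gamma .
\]
If $\Pi_\gamma$ is of type $FP_n$, this says that $[\pm\chi_\gamma]\in\Sigma^n(\Pi_\gamma,\Z)$. However, $(N_n)$ can be checked without knowing any finiteness property of $\Pi_\gamma$. Our general result is the following.

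\begin{theorem}\label{main}
Let $\Phi$ be a reduced irreducible root system of rank at least $3$. Let $\Gamma$ be the group of integer points of the simply connected Chevalley group of type $\Phi$, with root elements $x_\alpha(a)$. Let $1\to K\to G\to\Gamma\to1$ be exact, with $G$ of type $FP_n$, $n\geq1$. The following are equivalent:

a) $K$ is of type $FP_n$;

b) every element of infinite order of $\Gamma$ satisfies $(N_n)$;

c) for each $\alpha\in\Phi$, the element $x_\alpha(1)$ lies in an abelian subgroup generated by finitely many elements that satisfy $(N_n)$.
\end{theorem}

Let $S_g$ be the closed orientable surface of genus $g$ and $\Mod_g$ its mapping class group. The \emph{Torelli group} $\I_g$ is the kernel of the action on $H_1(S_g;\Z)$, so there is an exact sequence
\begin{equation}\label{torelli-seq}
1\to\I_g\to\Mod_g\to\Sp_{2g}(\Z)\to1 .
\end{equation}
We write $\I_{g,1}$ and $\I_g^1$ for the Torelli groups of the surfaces with one puncture and with one boundary component.

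Determining the finiteness properties of these groups is an old problem, see \cite[Problem 2.9]{Kirby}, \cite[Section 5]{Farb} and \cite{Hain}. McCullough and Miller \cite{MM} showed that $\I_2$ is not finitely generated, and Johnson \cite{J2} showed that $\I_g$ is finitely generated for $g\geq3$. The group $H_k(\I_g;\Z)$ is infinitely generated for $2g-3\leq k\leq 3g-5$, by Bestvina, Bux and Margalit \cite{BBM} and Gaifullin \cite{G1}. Minahan and Putman \cite{MP} proved that $H_2(\I_g;\Q)$ is finite dimensional for $g\geq5$.

The closest earlier work is the recent theorem of Gaifullin \cite{G2} that $H_k(\I_g;\Z)$ is finitely generated for $k\leq g-2$; he treats $H_2(\I_3;\Z)$ in \cite{G3}. Finite generation of homology is much weaker than type $FP_n$, and we know of no published proof of $FP_n$ for any $n\geq2$ and $g\geq3$. We obtain it in the whole of Gaifullin's range.

\begin{theorem}\label{torelli}
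For $g\geq3$ the groups $\I_g$, $\I_{g,1}$ and $\I_g^1$ are of type $FP_{g-2}$.
\end{theorem}

In particular, in degrees up to $g-2$, every finite index subgroup of these groups has finitely generated homology with coefficients in any module that is finitely generated over $\Z$.

Two ingredients of the proof are taken from \cite{G2}, and the idea of combining them is Gaifullin's. They are Minahan's theorem on the complex of homologous curves \cite{Min} and Tavgen's theorem on bounded generation \cite{Tav}. In \cite{G2} they are applied to the $\Sp_{2g}(\Z)$-module $H_k(\I_g;\Z)$. Property $FP_n$ concerns instead a syzygy module over $\Z\I_g$, on which $\Sp_{2g}(\Z)$ does not act. Each relation of $\Sp_{2g}(\Z)$ holds there only up to a finitely generated error, and bounded generation uses infinitely many relations. We control these errors by means of the centrality of $K_2$ over an infinite product of copies of $\Z$.

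Once Theorem \ref{torelli} is known, the higher Bieri--Neumann--Strebel--Renz invariants of the Torelli group can be studied. Write $\gamma_jG$ for the lower central series of a group $G$, with $\gamma_1G=G$.

\begin{theorem}\label{johnson}
Let $g\geq4$ and let $\I$ be one of $\I_g$, $\I_{g,1}$, $\I_g^1$. Then $\Sigma^{g-3}(\I,\Z)$ is the whole character sphere, and every subgroup of $\I$ that contains $\gamma_j\I$ for some $j$ is of type $FP_{g-3}$. This applies to every algebraic fiber of $\I$, to the Johnson kernel and to every term of the Johnson filtration.
\end{theorem}

Ershov and He \cite{EH} proved that the Johnson kernel is finitely generated for $g\geq12$. Church, Ershov and Putman \cite{CEP} proved finite generation of the subgroups containing $\gamma_j\I$ for $g\geq\max\{4,2j-1\}$, and we borrow their use of Zariski density. The range in Theorem \ref{johnson} does not depend on $j$, thanks to the following general fact.

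\begin{proposition}\label{lcs}
Let $G$ be a group whose commutator subgroup is of type $FP_n$, $n\geq 1$. Then $\gamma_jG$ is of type $FP_n$ for all $j\geq2$.
\end{proposition}

\begin{remark}
1) By Theorem \ref{torelli} and \cite{G1}, the largest $n$ for which $\I_g$ is of type $FP_n$ lies between $g-2$ and $2g-4$. So it grows linearly with $g$. We do not determine its exact value.

2) Our results are homological. We make no claim about finite presentability, which is what separates type $FP_n$ from type $F_n$ when $n\geq 2$.
\end{remark}

Theorem \ref{main} is proved in Section \ref{proofs}, Proposition \ref{lcs} in Section \ref{criteria}, and Theorems \ref{torelli} and \ref{johnson} in Section \ref{applications}.

\section{Preliminaries}\label{prel}

For a finitely generated group $G$, the sphere $S(G)$ is the set of characters modulo positive scalars. We use the invariant $\Sigma^n(G,\Z)\subseteq S(G)$ of \cite{BR}, which is preserved by the automorphisms of $G$, only through the next theorem.

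\begin{theorem}\label{sigma}
Let $G$ be of type $FP_n$, $n\geq 1$.

a) \cite{BR} A subgroup $N\supseteq[G,G]$ is of type $FP_n$ if and only if $[\chi]\in\Sigma^n(G,\Z)$ for all characters $\chi$ that vanish on $N$.

b) \cite{Sik}, \cite[Appendix]{Bieri} We have $[\chi]\in\Sigma^n(G,\Z)$ if and only if $H_i(G;\widehat{\Z G}_\chi)=0$ for all $i\leq n$.
\end{theorem}

Let $K$ be a normal subgroup of $G$ and let $L\to\Z$ be a free resolution by left $\Z K$-modules. For $g\in G$, a \emph{$g$-chain map} is an additive, augmentation preserving chain map $f\colon L\to L$ such that
\[
f(kc)=(gkg^{-1})f(c)\qquad\text{for } k\in K,\ c\in L .
\]
By the comparison theorem for resolutions, $g$-chain maps exist, and any two are homotopic through a homotopy that satisfies the same formula. The composite of a $g$-chain map and a $g'$-chain map is a $gg'$-chain map. Multiplication by $k\in K$ is a $k$-chain map. These maps induce the usual action of $G/K$ on the homology and cohomology of $K$ \cite[III.8]{Brown}.

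Let $\mathbf G$ be the simply connected Chevalley group scheme of type $\Phi$ and let $A$ be a commutative ring. Let $F_A$ be the free product of copies $\{y_\alpha(a)\mid a\in A\}$ of the additive group of $A$, one for each $\alpha\in\Phi$. For $w\in F_A$ we write $|w|$ for the \emph{syllable length}, the least number of factors $y_\alpha(a)$ with product $w$. The \emph{Steinberg relators} are the elements
\begin{equation}\label{steinberg}
[y_\alpha(a),y_\beta(b)]\cdot\Bigl(\prod_{i,j>0}y_{i\alpha+j\beta}(N_{\alpha\beta ij}a^ib^j)\Bigr)^{-1},\qquad \alpha\neq\pm\beta,\quad a,b\in A,
\end{equation}
and their inverses. The product runs over the roots of the form $i\alpha+j\beta$, and the integers $N_{\alpha\beta ij}$ are those of Chevalley's commutator formula. The syllable lengths of these relators are bounded. The Steinberg group $\St(\Phi,A)$ is the quotient of $F_A$ by their normal closure. It maps to $\mathbf G(A)$ by $y_\alpha(a)\mapsto x_\alpha(a)$.

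\begin{theorem}\label{chevalley}
Let $\Phi$ be reduced and irreducible of rank at least $3$, and let $\Gamma=\mathbf G(\Z)$.

a) \cite{BS} $\Gamma$ is finitely presented and of type $FP_\infty$.

b) \cite{Tav} There is an integer $b$ such that every element of $\Gamma$ is a product of at most $b$ elements $x_\alpha(a)$ with $a\in\Z$.

c) \cite{LSV} For every commutative ring $A$, the kernel of $\St(\Phi,A)\to\mathbf G(A)$ is central.
\end{theorem}

Part c) is due to van der Kallen \cite{vdK1} for special linear groups and to Lavrenov \cite{Lav} for symplectic groups.

A complex is \emph{$k$-acyclic} if its reduced integral homology vanishes in degrees $\leq k$. Thus every complex is $(-2)$-acyclic, and $(-1)$-acyclic means non-empty. A join of $(a_i-2)$-acyclic complexes is $(\sum a_i-2)$-acyclic.

\section{Proof of the criterion}\label{proofs}

In this section $1\to K\to G\to\Gamma\to1$ is as in Theorem \ref{main}. The group $F=F_\Z$ is free on the finite set $\mathcal X=\{y_\alpha(1)\mid\alpha\in\Phi\}$, and it maps onto $\Gamma$.

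We begin with a uniform version of Theorem \ref{chevalley} c). Passing to an infinite product of rings to obtain uniform bounds is a known device, see for instance \cite{vdK2}.

\begin{lemma}\label{central}
For each $\ell$ there is $d$ with the following property. If $\kappa\in\Ker(F\to\Gamma)$, $|\kappa|\leq\ell$ and $s\in\mathcal X^{\pm1}$, then $s\kappa s^{-1}\kappa^{-1}$ is a product in $F$ of elements $uru^{-1}$, where $r$ is a Steinberg relator and $|u|\leq d$.
\end{lemma}

\begin{proof}
There are finitely many choices of $s=y_\beta(\pm1)$ and of a sequence of roots $\alpha_1,\dots,\alpha_\ell$, so we may fix them. Put
\[
J=\{(a_1,\dots,a_\ell)\in\Z^\ell\mid x_{\alpha_1}(a_1)\cdots x_{\alpha_\ell}(a_\ell)=1\}.
\]
Let $A$ be the ring of all functions $J\to\Z$, and let $\mathbf a_1,\dots,\mathbf a_\ell\in A$ be the coordinate functions. The element $\kappa_A=y_{\alpha_1}(\mathbf a_1)\cdots y_{\alpha_\ell}(\mathbf a_\ell)$ has trivial image in $\mathbf G(A)$, as one checks at each point of $J$. By Theorem \ref{chevalley} c) there is an identity
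\[
y_\beta(\pm1)\,\kappa_A\,y_\beta(\pm1)^{-1}\kappa_A^{-1}=\prod_{i=1}^m u_ir_iu_i^{-1}
\]
in $F_A$, with Steinberg relators $r_i$. Evaluation at a point of $J$ is a homomorphism $F_A\to F$. It sends Steinberg relators to Steinberg relators and does not increase syllable length. Take $d=\max|u_i|$.
\end{proof}

For the next three lemmas assume that $K$ is of type $FP_{n-1}$. Fix a free resolution $L\to\Z$ over $\Z K$ with $L_i$ finitely generated for $i\leq n-1$, and put
\[
Z=\partial L_n\subseteq L_{n-1}.
\]
If $Z$ is finitely generated then $K$ is of type $FP_n$. By a submodule we always mean a $\Z K$-submodule of $Z$. We call it \emph{small} if it lies in a finitely generated submodule of $Z$.

A \emph{$g$-map} is the restriction to $Z$ of a $g$-chain map. We say that it \emph{covers} the image of $g$ in $\Gamma$. It sends submodules to submodules, and small ones to small ones. Two $g$-maps differ by the restriction of $\partial\eta$, where $\eta\colon L_{n-1}\to L_n$ is part of a homotopy. Since $L_{n-1}$ is finitely generated,
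\begin{equation}\label{difference}
\text{the difference of two $g$-maps has small image.}
\end{equation}
For a submodule $Y$, write $f\sim_Yf'$ if $(f-kf')(Z)\subseteq Y$ for some $k\in K$. This is an equivalence relation on the monoid of all $g$-maps, $g\in G$. For $e,f,f'$ in this monoid the following hold, the last one by \eqref{difference}.
\begin{itemize}
\item[(P1)] If $f\sim_Yf'$, then $f(B)\subseteq f'(B)+Y$ for every submodule $B$.
\item[(P2)] If $f\sim_Yf'$, then $fe\sim_Yf'e$ and $ef\sim_{e(Y)}ef'$.
\item[(P3)] If $f$ and $f'$ cover the same element of $\Gamma$, then $f\sim_Yf'$ for some small $Y$.
\end{itemize}

\begin{definition}
A subgroup $U\leq\Gamma$ is \emph{tame} if, for each finite set $E$ of maps covering elements of $U$, every small submodule lies in a small $E$-invariant submodule.
\end{definition}

Subgroups of tame subgroups are tame. By (P1) and (P3), it is enough to test one finite set $E$ that covers a generating set of $U$ as a monoid.

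\begin{lemma}\label{cyclic}
If $\gamma$ satisfies $(N_n)$, then $\langle\gamma\rangle$ is tame.
\end{lemma}

\begin{proof}
Write $\Pi_\gamma=K\rtimes\langle s\rangle$, where $s$ lifts $\gamma$. The Novikov ring $\Lambda$ of $\chi_\gamma$ consists of the series $\sum_{j\geq j_0}s^j\lambda_j$ with $\lambda_j\in\Z K$. For $i\leq n-1$ the module $L_i$ is free of finite rank. Hence $\Lambda\otimes_{\Z K}L_i$ is the set of series $\sum_{j\geq j_0}s^j\otimes c_j$ with $c_j\in L_i$, and the differential acts on each coefficient.

Let $f$ be an $s^{-1}$-chain map. The chain map $\theta(\lambda\otimes c)=\lambda s\otimes f(c)$ induces the action of a generator of $\langle\gamma\rangle$ on $H_*(K;\Lambda)$. In the exact Wang sequence
\[
H_n(\Pi_\gamma;\Lambda)\longrightarrow H_{n-1}(K;\Lambda)\xrightarrow{\ 1-\theta\ }H_{n-1}(K;\Lambda)
\]
the first group is zero, so $1-\theta$ is injective.

For $z\in Z$ consider the cycle
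\[
\zeta=\sum_{j\geq0}s^j\otimes f^j(z)\in\Lambda\otimes_{\Z K}L_{n-1}.
\]
Then $\zeta-\theta(\zeta)=1\otimes z$ is a boundary. Therefore $\zeta$ is a boundary, say $\zeta=\sum_{i=1}^m\lambda_i\otimes z_i$ with $\lambda_i\in\Lambda$ and $z_i\in Z$. Comparing coefficients shows that every $f^j(z)$ lies in the submodule generated by $z_1,\dots,z_m$. It follows that $\sum_{j\geq0}f^j(Y)$ is small whenever $Y$ is small. Using $-\chi_\gamma$, we get the same conclusion for an $s$-map $f'$.

Now let $Y$ be small. Enlarge it so that $ff'\sim_Y1\sim_Yf'f$. By (P1), the small submodule $\sum_{j\geq0}\bigl(f^j(Y)+(f')^j(Y)\bigr)$ is invariant under $f$ and $f'$.
\end{proof}

\begin{lemma}\label{extension}
Let $V\leq\Gamma$ be finitely generated and tame. If $\gamma$ normalizes $V$ and $\langle\gamma\rangle$ is tame, then $V\langle\gamma\rangle$ is tame.
\end{lemma}

\begin{proof}
Let $E$ be a finite set of maps covering monoid generators of $V$, and let $f_\pm$ cover $\gamma^{\pm1}$. For $e\in E$ choose composites $e_\pm$ of members of $E$ such that $ef_\pm$ and $f_\pm e_\pm$ cover the same element.

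Let $Y$ be small. Enlarge it so that $ef_\pm\sim_Yf_\pm e_\pm$ for all $e\in E$ and $f_\pm f_\mp\sim_Y1$. Enlarge it again so that it is $E$-invariant. By (P1), if $B$ is $E$-invariant then so is $Y+f_\pm(B)$. By induction each $\sum_{j=0}^mf_\pm^j(Y)$ is $E$-invariant. Thus $\sum_{j\geq0}\bigl(f_+^j(Y)+f_-^j(Y)\bigr)$ is invariant under $E$ and under $f_\pm$. It is small because $\langle\gamma\rangle$ is tame.
\end{proof}

Lift $F\to\Gamma$ to a homomorphism $F\to G$, written $w\mapsto\tilde w$. For each $s\in\mathcal X^{\pm1}$ fix an $\tilde s$-map $f_s$. For a reduced word $w=s_1\cdots s_m$ in $\mathcal X^{\pm1}$ put $f_w=f_{s_1}\cdots f_{s_m}$.

The next lemma is the descent from $\Pi=K\rtimes F$ to $G$. It plays the role that Kuckuck's criterion \cite{Ku} plays in \cite{KV}. It is a higher dimensional homological analogue of the equivariant presentations of \cite{DP,KP}. A related use of $g$-chain maps, for fiber products, appears in \cite{CS}.

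\begin{lemma}\label{descent}
There is a finitely generated submodule $Y$ such that $Z$ is the only submodule that contains $Y$ and is invariant under all $f_s$, $s\in\mathcal X^{\pm1}$.
\end{lemma}

\begin{proof}
Let $R\subseteq F$ be a finite set of defining relators for $\Gamma$. The kernel of the epimorphism $\Pi=K\rtimes F\to G$ is the normal closure of the elements $\tilde\rho^{-1}\rho$, $\rho\in R$, where $\tilde\rho\in K$.

Let $Y$ run over the finitely generated submodules that contain the images of all the maps $f_sf_{s^{-1}}-1$ and $f_\rho-\tilde\rho$. By \eqref{difference} these form a directed set with union $Z$. Let $M_Y$ be the quotient of $Z$ by the smallest submodule that contains $Y$ and is invariant under all $f_s$. The $f_s$ make $M_Y$ a $\Pi$-module, and the action factors through $G$. We obtain a direct system of $G$-modules with $\varinjlim M_Y=0$. We must show that some $M_Y$ is zero.

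If a group is of type $FP_m$, its cohomology in degrees $\leq m$ sends direct systems with limit zero to direct systems with limit zero, because a cochain is determined by finitely many values. Applying this to $G$, $K$ and $\Gamma$ gives
\[
\varinjlim H^n(G;M_Y)=0,\qquad \varinjlim H^p\bigl(\Gamma;H^q(K;M_Y)\bigr)=0\quad\text{for } q\leq n-1 \text{ and all } p.
\]
The direct limit of the Lyndon--Hochschild--Serre spectral sequences then yields
\[
\varinjlim H^n(K;M_Y)^\Gamma=0 .
\]
Let $\psi_Y\colon L_n\to Z\to M_Y$ be the differential followed by the projection. These are compatible cocycles. The element $\tilde s$ sends the class of $\psi_Y$ to the class of the cocycle that maps $c$ to the image of $f_sf_{s^{-1}}(\partial c)$, and this cocycle is $\psi_Y$ again. So the classes $[\psi_Y]$ are $\Gamma$-invariant, and one of them vanishes.

For such a $Y$ the surjection $\psi_Y$ factors through a $\Z K$-linear map $L_{n-1}\to M_Y$. Hence $M_Y$ is finitely generated over $\Z K$, and it becomes zero after enlarging $Y$.
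\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $K$ is of type $FP_n$ then so is every $\Pi_\gamma$, and Theorem \ref{sigma} gives b). Clearly b) implies c). Assume c). Every group is of type $FP_0$ and $(N_n)$ implies $(N_{n-1})$, so by induction on $n$ we may assume that $K$ is of type $FP_{n-1}$. We will show that $Z$ is small, hence finitely generated.

\emph{Step 1: all Steinberg relators hold modulo a single small submodule.}
By Lemmas \ref{cyclic} and \ref{extension}, each $\langle x_\alpha(1)\rangle$ is tame. Fix roots $\alpha\neq\pm\beta$. Let $\mathcal X'\subseteq\mathcal X$ correspond to the roots $i\alpha+j\beta$ with $i,j\geq0$, and let $U\leq\Gamma$ be generated by the image of $\mathcal X'$. List these generators in non-increasing order of $i+j$. By the commutator formula, each one normalizes the subgroup generated by its predecessors. So $U$ is finitely presented, and it is tame by Lemma \ref{extension}.

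Choose a small $Y$ such that $f_sf_{s^{-1}}\sim_Y1$ for $s\in(\mathcal X')^{\pm1}$, and $f_\rho\sim_Y1$ for $\rho$ in a finite set of defining relators of $U$ on $\mathcal X'$. Enlarge $Y$ to a small submodule invariant under these $f_s$. By (P2), $\sim_Y$ is then a congruence on the monoid that they generate, and the quotient monoid is a quotient of $U$. Hence $f_r\sim_Y1$ for every word $r$ in $\mathcal X'$ that is trivial in $U$. This includes the relators \eqref{steinberg} of the pair $\alpha,\beta$, for all $a,b\in\Z$, and their inverses.

There are finitely many pairs of roots. So there is a small submodule $Y_0$, containing the one given by Lemma \ref{descent}, such that
\[
f_sf_{s^{-1}}\sim_{Y_0}1\quad\text{for } s\in\mathcal X^{\pm1},\qquad f_r\sim_{Y_0}1\quad\text{for all Steinberg relators } r\in F.
\]
By tameness of the root subgroups we can choose small submodules $Y_0\subseteq Y_1\subseteq\cdots$ with $f_s^j(Y_i)\subseteq Y_{i+1}$ for all $s\in\mathcal X^{\pm1}$ and $j\geq0$. We abbreviate $\sim_{Y_i}$ to $\sim_i$. For $u,v\in F$ we have
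\begin{equation}\label{levels}
f_u(Y_i)\subseteq Y_{i+|u|},\qquad f_uf_v\sim_{|u|}f_{uv}.
\end{equation}
The first formula is clear. For the second, each cancellation in $uv$ replaces some $f_{u'}f_sf_{s^{-1}}f_{v'}$ by $f_{u'}f_{v'}$, where $u'$ is a prefix of $u$. By (P2) these two maps are equivalent modulo $f_{u'}(Y_0)\subseteq Y_{|u|}$.

\emph{Step 2: relations of bounded syllable length commute uniformly with the generators.}
Let $b$ be as in Theorem \ref{chevalley} b), put $\ell=2b+1$, and set
\[
\Omega=\{\kappa\in\Ker(F\to\Gamma)\mid |\kappa|\leq\ell\}.
\]
We claim that there is $c\geq\ell+1$ such that
\begin{equation}\label{commute}
f_sf_\kappa\sim_cf_\kappa f_s\qquad\text{for all } s\in\mathcal X^{\pm1},\ \kappa\in\Omega .
\end{equation}
Let $P_c$ be the set of $p\in F$ such that $f_{pw}\sim_cf_w$ for all $w\in F$. Since $\sim_c$ is an equivalence relation, $P_c$ is a subgroup. If $r$ is a Steinberg relator and $c\geq|u|+|r|$, then \eqref{levels} and (P2) give
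\[
f_{uru^{-1}w}\sim_cf_uf_{ru^{-1}w}\sim_cf_uf_rf_{u^{-1}w}\sim_cf_uf_{u^{-1}w}\sim_cf_w ,
\]
so $uru^{-1}\in P_c$. By Lemma \ref{central}, for large $c$ the subgroup $P_c$ contains $s\kappa s^{-1}\kappa^{-1}$ for all $s\in\mathcal X^{\pm1}$ and $\kappa\in\Omega$. Taking $w=\kappa s$ gives $f_{s\kappa}\sim_cf_{\kappa s}$, and \eqref{commute} follows from \eqref{levels}.

\emph{Step 3: these relations generate $Z$.}
For $\Delta\subseteq\Omega$, let $Z(\Delta)$ be the smallest submodule that contains $Y_\ell$ and is invariant under $f_\kappa$ for all $\kappa\in\Delta$. We claim that $Z(\Omega)=Z$.

Let $w=s_1\cdots s_m\in F$. Choose $v_i\in F$ with $|v_i|\leq b$ and with the same image in $\Gamma$ as $s_1\cdots s_i$, where $v_0=1$. Then $\kappa_i=v_{i-1}s_iv_i^{-1}$ lies in $\Omega$, and $w=\kappa_1\cdots\kappa_mv_m$. By \eqref{levels} and (P1),
\[
f_{v_m}(Y_0)\subseteq Y_\ell,\qquad f_{\kappa v}(Y_0)\subseteq f_\kappa\bigl(f_v(Y_0)\bigr)+Y_\ell\quad\text{for }\kappa\in\Omega,\ v\in F.
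\]
Hence $f_w(Y_0)\subseteq Z(\Omega)$. On the other hand $f_sf_w\sim_0f_{sw}$, so $\sum_{w\in F}f_w(Y_0)$ is invariant under all $f_s$. It equals $Z$ by Lemma \ref{descent}, which proves the claim.

\emph{Step 4: finitely many of them suffice.}
By Step 3, $Z$ is the directed union of the $Z(\Delta)$ with $\Delta$ finite. Since $Y_c$ is small, we can fix a finite $\Delta$ with $Y_c\subseteq Z(\Delta)$.

The submodule $Z(\Delta)$ is small. Indeed, by (P3) there is a small $Y'$ with $f_\kappa\sim_{Y'}1$ for all $\kappa\in\Delta$. Then $Y_\ell+Y'$ is invariant under these $f_\kappa$, so it contains $Z(\Delta)$.

Let $s\in\mathcal X^{\pm1}$, and consider the submodule $B=\{z\in Z\mid f_s(z)\in Z(\Delta)\}$. It contains $Y_\ell$, because $f_s(Y_\ell)\subseteq Y_{\ell+1}\subseteq Y_c$. For $\kappa\in\Delta$, \eqref{commute} and (P1) give
\[
f_sf_\kappa(B)\subseteq f_\kappa f_s(B)+Y_c\subseteq Z(\Delta),
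\]
so $B$ is invariant under $f_\kappa$. Therefore $Z(\Delta)\subseteq B$, that is, $Z(\Delta)$ is invariant under $f_s$. Lemma \ref{descent} now gives $Z=Z(\Delta)$, and so $Z$ is small.
\end{proof}

\section{Some vanishing results for Novikov homology}\label{criteria}

\subsection{Actions with central elements in the stabilizers}

Central elements of cell stabilizers are a standard tool of $\Sigma$-theory, see \cite{MMV}. We need a version that assumes neither cocompactness nor any finiteness of the stabilizers.

\begin{lemma}\label{action}
Let a group $H$ act on an $(n-1)$-acyclic simplicial complex $X$, $n\geq1$, so that the stabilizer $H_\sigma$ of each simplex $\sigma$ fixes $\sigma$ pointwise. For each $\sigma$ let $z_\sigma$ be a central element of $H_\sigma$.

a) If $\chi$ is a character of $H$ with $\chi(z_\sigma)\neq0$ for all $\sigma$, then $H_i(H;\widehat{\Z H}_\chi)=0$ for $i\leq n$.

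b) If $H$ is of type $FP_n$, there is a finite set $\mathcal F$ of simplices such that $[\chi]\in\Sigma^n(H,\Z)$ for every character $\chi$ with $\chi(z_\sigma)\neq0$ for all $\sigma\in\mathcal F$.
\end{lemma}

\begin{proof}
Let $L\to\Z$ be a free resolution over $\Z H$. In case b) choose it finitely generated in degrees $\leq n$. The augmented complex $L\otimes_\Z C_*(X)$, with the diagonal action, is exact in degrees $\leq n-1$. So there is an augmentation preserving $\Z H$-chain map $L_{\leq n}\to L\otimes C_*(X)$.

Its image lies in $L\otimes C_*(X_0)$ for an invariant subcomplex $X_0$. In case a) take $X_0=X$. In case b) we can take $X_0$ with finitely many orbits of simplices. In both cases let $\mathcal F$ be a set of representatives for the orbits of simplices of $X_0$. The composite $L_{\leq n}\to L\otimes C_*(X_0)\to L$ is homotopic to the inclusion. Hence the map from equivariant homology
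\[
H_i^H(X_0;M)\to H_i(H;M)
\]
is onto for all $i\leq n$ and all coefficient modules $M$.

Take $M=\widehat{\Z H}_\chi$ and $\sigma\in\mathcal F$. Since $\chi(z_\sigma)\neq0$, the element $1-z_\sigma$ is a unit of the Novikov ring. Multiplication by it is thus an automorphism of the $H_\sigma$-module $M$. It induces zero on $H_*(H_\sigma;M)$, because central elements act trivially on homology. So $H_*(H_\sigma;M)=0$. The spectral sequence \cite[VII.7]{Brown} gives $H_*^H(X_0;M)=0$. This proves a), and b) follows with Theorem \ref{sigma} b).
\end{proof}

\subsection{The lower central series}

\begin{proof}[Proof of Proposition \ref{lcs}]
Let $j\geq2$ and suppose that $K=\gamma_jG$ is of type $FP_n$. Since $\gamma_{j+1}G\supseteq[K,K]$, by Theorem \ref{sigma} it suffices to prove that $H_i(K;\widehat{\Z K}_\chi)=0$ for $i\leq n$ and every character $\chi$ of $K$ that vanishes on $\gamma_{j+1}G$.

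Such a $\chi$ is invariant under conjugation by $G$. It is non-zero on some commutator $[a,b]=aba^{-1}b^{-1}$ with $a\in G$ and $b\in\gamma_{j-1}G$. These commutators are bimultiplicative modulo $\gamma_{j+1}G$. So, after inverting $a$ if necessary, there is $\delta>0$ with
\[
\chi([a^m,b^m])=-m^2\delta\qquad\text{for all } m\geq1 .
\]
Let $L\to\Z$ be a free resolution over $\Z K$ with finite bases in degrees $\leq n$. For $c\in L_i$, $i\leq n$, let $v(c)$ be the least value of $\chi$ on the elements of $K$ that occur in the coordinates of $c$, with $v(0)=\infty$. For $t\in\{a^{\pm1},b^{\pm1}\}$ choose a $t$-chain map $f_t$. Since the bases are finite and $\chi$ is $G$-invariant, there is a constant $C$ with $v(f_t(c))\geq v(c)-C$ for all such $t$ and $c$.

The chain map
\[
\varphi=[a^m,b^m]^{-1}f_a^mf_b^mf_{a^{-1}}^mf_{b^{-1}}^m
\]
is $\Z K$-linear and preserves the augmentation, so it is homotopic to the identity. It satisfies $v(\varphi(c))\geq v(c)+m^2\delta-4mC$. Fix $m$ with $m^2\delta>4mC$. The geometric series then shows that $1-\varphi$ is invertible on $\widehat{\Z K}_\chi\otimes_{\Z K}L_i$ for $i\leq n$. Every cycle of degree $\leq n$ is therefore the image of a cycle under the null-homotopic map $1-\varphi$, and so is a boundary.
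\end{proof}

\section{Applications for Torelli groups}\label{applications}

A \emph{curve} on a surface $S$ is an isotopy class of simple closed curves that do not bound a disc with at most one puncture. For this purpose boundary components count as punctures. The simplices of the curve complex $\CC(S)$ are the non-empty sets of pairwise disjoint curves. For a primitive class $x\in H_1(S_g;\Z)$, Putman's \emph{complex of homologous curves} $\CC_x$ \cite{Put} is the full subcomplex of $\CC(S_g)$ on the curves that represent $x$ when suitably oriented. We write $T_c$ for the Dehn twist about $c$, and refer to \cite{FM} for standard facts on mapping class groups.

\begin{theorem}\label{curves}
a) \cite{Min} For $g\geq3$ the complex $\CC_x$ is $(g-3)$-acyclic.

b) \cite{Loo} For $h\geq2$ the full subcomplex of $\CC(S_h)$ on the separating curves is $(h-3)$-connected.

c) \cite[Section 7]{KLS} Let $S$ be an orientable surface of finite type with positive genus and negative Euler characteristic, and let $S'$ be $S$ with one more puncture. Let $\CC'\subseteq\CC(S')$ be the full subcomplex on the curves that are still curves in $S$. Under the forgetful map $\phi\colon\CC'\to\CC(S)$, the preimage of an interior point of any simplex is a tree.
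\end{theorem}

We use c) in the following form, identifying a poset with its order complex.

\begin{lemma}\label{forget}
For any set $\mathcal P$ of simplices of $\CC(S)$, the map of posets $\phi^{-1}(\mathcal P)\to\mathcal P$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $\tau\in\mathcal P$. The poset $\{\sigma\in\phi^{-1}(\mathcal P)\mid\phi(\sigma)\supseteq\tau\}$ deformation retracts onto $\{\sigma\mid\phi(\sigma)=\tau\}$, by discarding the vertices that do not map into $\tau$. The latter is the poset of cells of the tree in Theorem \ref{curves} c). Apply Quillen's fiber lemma \cite[Proposition 1.6]{Qui}.
\end{proof}

\begin{lemma}\label{pure}
Let $g\geq3$ and let $\I$ be one of $\I_g$, $\I_{g,1}$, $\I_g^1$. If $f\in\I$ preserves a set $\sigma$ of disjoint curves that represent a primitive class $x$, then $f$ fixes each of them.
\end{lemma}

\begin{proof}
The dual graph of $\sigma$ is a cycle, oriented by $x$, and $f$ acts on it by a rotation. The genera of the complementary pieces add up to $g-1$. So some piece carries classes $a,b$ with intersection number $\langle a,b\rangle=1$. If $f$ moved this piece, we would have $\langle a,b\rangle=\langle f(a),b\rangle=0$. Thus the rotation is trivial.
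\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
The group $\Mod_g$ is of type $FP_\infty$ \cite{Har}, and $\Sp_{2g}$ is the simply connected Chevalley group of type $C_g$. We verify condition c) of Theorem \ref{main} for the sequence \eqref{torelli-seq}, with $n=g-2$.

Let $x$ be primitive and let $t_x(y)=y+\langle x,y\rangle x$ be the associated transvection. The group $\Pi_{t_x}$ acts on $\CC_x$, which is $(n-1)$-acyclic. Let $\sigma$ be a simplex and $c$ one of its vertices. The twist $T_c$ maps to $t_x^{\pm1}$ and fixes every vertex of $\sigma$. So the stabilizer of $\sigma$ in $\Pi_{t_x}$ is generated by $T_c$ and the stabilizer of $\sigma$ in $\I_g$. By Lemma \ref{pure} it fixes $\sigma$ pointwise, and hence $T_c$ is central in it. Lemma \ref{action} a) shows that $t_x$ satisfies $(N_n)$.

Fix a symplectic basis of $H_1(S_g;\Z)$. For a long root $\alpha$, the element $x_\alpha(1)$ is $t_u^{\pm1}$ for a basis vector $u$. For a short root it is
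\[
y\mapsto y\pm\bigl(\langle u,y\rangle v+\langle v,y\rangle u\bigr),
\]
where $u,v$ are distinct basis vectors with $\langle u,v\rangle=0$. This map equals $(t_{u+v}t_u^{-1}t_v^{-1})^{\pm1}$, and the three transvections commute. So c) holds, and $\I_g$ is of type $FP_{g-2}$.

Type $FP_n$ is closed under extensions. The other two cases therefore follow from the exact sequences $1\to\pi_1(S_g)\to\I_{g,1}\to\I_g\to1$ and $1\to\Z\to\I_g^1\to\I_{g,1}\to1$.
\end{proof}

For Theorem \ref{johnson} the central elements must lie in the Torelli group. Simplices of $\CC_x$ of positive dimension provide such elements, namely bounding pair maps. To discard the vertices we need to know their links.

Consider a surface of genus $h$ with $m+2$ punctures, two of which are called $p$ and $q$. Let $\LL_{h,m}$ be the full subcomplex of its curve complex on the curves that separate $p$ from $q$. Complexes of this kind also appear in \cite{Min}, and we claim no novelty for the next lemma. The first part of its proof is an argument of Harer \cite{Har}.

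\begin{lemma}\label{link}
For $h\geq1$ and $m\geq0$ the complex $\LL_{h,m}$ is $(h+m-3)$-acyclic.
\end{lemma}

\begin{proof}
We first pass from $m$ to $m+1$. Let $y$ be the new puncture. Call a vertex of $\LL_{h,m+1}$ \emph{special} if it bounds a disc whose punctures are exactly $y$ and one of $p,q$. Special vertices exist, and no two of them are adjacent. The other vertices span the subcomplex $\phi^{-1}(\LL_{h,m})$, where $\phi$ forgets $y$.

The link of a special vertex is mapped isomorphically onto $\LL_{h,m}$ by $\phi$. By Lemma \ref{forget}, its inclusion in $\phi^{-1}(\LL_{h,m})$ is a homotopy equivalence. Adding one special vertex thus gives a contractible complex. Adding the rest gives, up to homotopy, a wedge of suspensions of $\LL_{h,m}$. So for each $h$ it is enough to treat $m=0$.

We now use induction on $h$. For $h=1$ there is nothing to prove. Let $h\geq2$, and let $\mathcal S$ be the complex of curves that cut the twice punctured surface into two pieces of positive genus. It contains $\LL_{h,0}$. It is $(h-3)$-acyclic, by Theorem \ref{curves} b) and two applications of Lemma \ref{forget}. So it suffices to show that $H_i(\mathcal S,\LL_{h,0})=0$ for $i\leq h-2$.

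Each vertex $c$ of $\mathcal S$ outside $\LL_{h,0}$ bounds a unique subsurface $D_c$ without punctures. For disjoint curves these subsurfaces are nested or disjoint. For a simplex $\sigma$, let $\tau(\sigma)$ be the set of those vertices $c$ of $\sigma$ outside $\LL_{h,0}$ for which $D_c$ is maximal. Put
\[
\mu(\sigma)=\sum_{c\in\tau(\sigma)}\bigl(2\operatorname{genus}(D_c)-1\bigr),
\]
which is minus the Euler characteristic of the union of these subsurfaces. Deleting a vertex of $\tau(\sigma)$ strictly decreases $\mu$, and deleting any other vertex does not change $\tau(\sigma)$. So $\mu$ filters $\mathcal S$ by subcomplexes, starting with $\LL_{h,0}$ at $\mu=0$.

Fix a non-empty value $\tau=\{c_1,\dots,c_r\}$ of $\tau(\sigma)$. Let $j_i$ be the genus of $D_{c_i}$ and put $h'=h-\sum j_i<h$. The simplices with $\tau(\sigma)=\tau$ are the unions of $\tau$ with a possibly empty simplex of the join
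\[
J_\tau=\LL_{h',r}*\mathcal S_1*\dots*\mathcal S_r .
\]
Here $\mathcal S_i$ is the complex of separating curves of $D_{c_i}$, and $\LL_{h',r}$ is formed in the complement of the $D_{c_i}$. Hence the homology in degree $i$ of each quotient of the filtration is a direct sum of groups $\widetilde H_{i-r}(J_\tau)$.

The complex $\mathcal S_i$ is $(j_i-3)$-acyclic. This is vacuous for $j_i=1$, and otherwise follows from Theorem \ref{curves} b) and Lemma \ref{forget}. The complex $\LL_{h',r}$ is $(h'-2)$-acyclic. This is vacuous for $h'=0$, and otherwise follows by induction since $r\geq1$. So $J_\tau$ is $(h-r-2)$-acyclic, and $\widetilde H_{i-r}(J_\tau)=0$ for $i\leq h-2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{johnson}]
Fix a primitive class $x$, and let $\mathcal P$ be the poset of simplices of $\CC_x$ of positive dimension. The barycentric subdivision of $\CC_x$ is obtained from $\mathcal P$ by attaching a cone over the subdivided link of each vertex. Cutting along the vertex identifies its link with $\LL_{g-1,0}$, which is $(g-4)$-acyclic by Lemma \ref{link}. So $H_i(\CC_x,\mathcal P)=0$ for $i\leq g-3$. By Theorem \ref{curves} a), $\mathcal P$ is $(g-4)$-acyclic.

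If $\I=\I_g$, put $X=\mathcal P$. In the other two cases put $X=\phi^{-1}(\mathcal P)$, where $\phi$ forgets the puncture or boundary component. By Lemma \ref{forget}, $X$ is $(g-4)$-acyclic in all cases, and $\I$ acts on it.

A simplex of $X$ is a chain $\sigma_0\subset\dots\subset\sigma_k$, and its stabilizer preserves each $\sigma_i$. Choose $c,c'\in\sigma_0$ that are distinct as curves of $S_g$. By Lemma \ref{pure}, the element $T_cT_{c'}^{-1}\in\I$ is central in the stabilizer. By Theorem \ref{torelli} we may apply Lemma \ref{action} b). We obtain finitely many elements $z_1,\dots,z_r$ of this form such that
\begin{equation}\label{generic}
\chi(z_1)\cdots\chi(z_r)\neq0\quad\Longrightarrow\quad[\chi]\in\Sigma^{g-3}(\I,\Z).
\end{equation}

Put $H=H_1(S_g;\R)$ and let $\omega\in\bigwedge^2H$ be the symplectic element. The representation $\bigwedge^3H$ of $\Sp_{2g}(\R)$ is the sum of two non-isomorphic irreducible representations. One is $V_0=\bigwedge^3H/(\omega\wedge H)$. The other is $H$, onto which $\bigwedge^3H$ maps by contraction. By Johnson's theorems \cite{J1,J3}, $V=H_1(\I;\R)$ is equivariantly isomorphic to $V_0$ for $\I_g$, and to $\bigwedge^3H$ in the other two cases. Moreover the class $[z_i]\in V$ is represented by
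\[
\pm(a_1\wedge b_1+\dots+a_j\wedge b_j)\wedge a_g
\]
for a suitable symplectic basis with $a_g=x$. Here $j$ is the genus of a side of $c\cup c'$ that contains no puncture or boundary component, so $1\leq j\leq g-2$.

This vector has non-zero contraction because $j\geq1$. It does not lie in $\omega\wedge H$ because $j\leq g-2$. Hence the $\Sp_{2g}(\R)$-orbit of each $[z_i]$ spans $V$.

Let $\chi$ be any character of $\I$, viewed as a linear form on $V$. Then $\gamma\mapsto\chi(\gamma[z_i])$ is a non-zero regular function on $\Sp_{2g}(\R)$. The variety $\Sp_{2g}$ is irreducible and $\Sp_{2g}(\Z)$ is Zariski dense in it. So some $\gamma\in\Sp_{2g}(\Z)$ makes all $r$ functions non-zero, and $[\chi\circ\gamma]\in\Sigma^{g-3}(\I,\Z)$ by \eqref{generic}. The action of $\gamma$ on $V$ is induced by an automorphism of $\I$, so $[\chi]\in\Sigma^{g-3}(\I,\Z)$ as well. Thus $\Sigma^{g-3}(\I,\Z)=S(\I)$.

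By Theorem \ref{sigma} a), $[\I,\I]$ is of type $FP_{g-3}$. By Proposition \ref{lcs}, so is every $\gamma_j\I$. A subgroup containing $\gamma_j\I$ has finitely generated nilpotent quotient by $\gamma_j\I$, and so it is also of type $FP_{g-3}$. Finally, algebraic fibers contain $\gamma_2\I$, and the Johnson filtration is a central series of $\I$, so its $j$-th term contains $\gamma_j\I$. Its second term is the Johnson kernel.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBM} M. Bestvina, K.-U. Bux, D. Margalit, \emph{The dimension of the Torelli group}, J. Amer. Math. Soc. 23 (2010).

\bibitem{Bieri} R. Bieri, \emph{Deficiency and the geometric invariants of a group}, with an appendix by P. Schweitzer, J. Pure Appl. Algebra 208 (2007).

\bibitem{BR} R. Bieri, B. Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. 63 (1988).

\bibitem{BS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

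\bibitem{Brown} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{CEP} T. Church, M. Ershov, A. Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. 24 (2022).

\bibitem{CS} T. Cohen, M. Shusterman, \emph{Virtual surjection and the $n$-$(n+1)$-$(n+2)$ theorem for discrete groups}, arXiv:2607.18079.

\bibitem{DP} M. Day, A. Putman, \emph{On the second homology group of the Torelli subgroup of $\mathrm{Aut}(F_n)$}, Geom. Topol. 21 (2017).

\bibitem{EH} M. Ershov, S. He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math. J. 167 (2018).

\bibitem{Farb} B. Farb, \emph{Some problems on mapping class groups and moduli space}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FV} S. Friedl, S. Vidussi, \emph{BNS invariants and algebraic fibrations of group extensions}, J. Inst. Math. Jussieu 22 (2023).

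\bibitem{G1} A. A. Gaifullin, \emph{On infinitely generated homology of Torelli groups}, St. Petersburg Math. J. 35 (2024).

\bibitem{G2} A. A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem{G3} A. A. Gaifullin, \emph{Finite generation of the second homology group of the genus three Torelli group}, arXiv:2611.20353.

\bibitem{Hain} R. Hain, \emph{Finiteness and Torelli spaces}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem{Har} J. Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem{J1} D. Johnson, \emph{An abelian quotient of the mapping class group $\I_g$}, Math. Ann. 249 (1980).

\bibitem{J2} D. Johnson, \emph{The structure of the Torelli group I: a finite set of generators for $\I$}, Ann. of Math. 118 (1983).

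\bibitem{J3} D. Johnson, \emph{The structure of the Torelli group III: the abelianization of $\I$}, Topology 24 (1985).

\bibitem{vdK1} W. van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. 39 (1977).

\bibitem{vdK2} W. van der Kallen, \emph{$SL_3(\mathbb C[X])$ does not have bounded word length}, Lecture Notes in Math. 966, Springer, 1982.

\bibitem{KP} M. Kassabov, A. Putman, \emph{Equivariant group presentations and the second homology group of the Torelli group}, Math. Ann. 376 (2020).

\bibitem{KLS} A. Kent, C. Leininger, S. Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).

\bibitem{Kirby} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem{KV} D. H. Kochloukova, S. Vidussi, \emph{Higher dimensional algebraic fiberings of group extensions}, J. London Math. Soc. 108 (2023).

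\bibitem{Ku} B. Kuckuck, \emph{Subdirect products of groups and the $n$-$(n+1)$-$(n+2)$ conjecture}, Q. J. Math. 65 (2014).

\bibitem{Lav} A. Lavrenov, \emph{Another presentation for symplectic Steinberg groups}, J. Pure Appl. Algebra 219 (2015).

\bibitem{LSV} A. Lavrenov, S. Sinchuk, E. Voronetsky, \emph{Centrality of $K_2$ for Chevalley groups: the pro-group approach}, Israel J. Math. 262 (2024).

\bibitem{Loo} E. Looijenga, \emph{Connectivity of complexes of separating curves}, Groups Geom. Dyn. 7 (2013).

\bibitem{MM} D. McCullough, A. Miller, \emph{The genus $2$ Torelli group is not finitely generated}, Topology Appl. 22 (1986).

\bibitem{MMV} J. Meier, H. Meinert, L. VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups}, Comment. Math. Helv. 73 (1998).

\bibitem{Min} D. Minahan, \emph{The acyclicity of the complex of homologous curves}, arXiv:2305.12548.

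\bibitem{MP} D. Minahan, A. Putman, \emph{The second rational homology of the Torelli group}, arXiv:2504.00211.

\bibitem{Put} A. Putman, \emph{A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. 54 (2008).

\bibitem{Qui} D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).

\bibitem{Sik} J.-C. Sikorav, \emph{Homologie de Novikov associ\'ee \`a une classe de cohomologie r\'eelle de degr\'e un}, Th\`ese d'\'Etat, Orsay, 1987.

\bibitem{Tav} O. I. Tavgen, \emph{Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR-Izv. 36 (1991).

\end{thebibliography}

\end{document}
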